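\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aff}{Aff}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
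\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Minimal hyperbolic planes in symmetric spaces]{Minimal isometric immersions of the hyperbolic plane into symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a Riemannian symmetric space, of any type and any rank, contains a piece of minimal surface with constant curvature $K<0$, then it contains a totally geodesic surface with the same curvature. Hence $K$ belongs to a finite list that can be read from the Lie algebra. The piece extends to a minimal isometric immersion of the whole hyperbolic plane, and its second fundamental form tends to zero in mean at infinity. As applications, we find all non zero constant curvatures of minimal surfaces in products of space forms, and we show that complete minimal surfaces of finite area and constant negative curvature in locally symmetric spaces are totally geodesic.
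\end{abstract}

\maketitle

\section{Introduction}

Minimal surfaces with constant intrinsic curvature $K$ in space forms were classified by E. Calabi \cite{calabi67} and R. Bryant \cite{bryant}. For $K<0$ there are only pieces of totally geodesic planes in hyperbolic spaces. Classifications are also known in complex space forms, in complex dimension $2$ \cite{km} or when the K\"ahler angle is constant \cite{ohnita}, in $\s^2\times\R$ \cite{tu}, and for Lagrangian surfaces in $\h^2\times\h^2$ \cite{gvwx}.

In higher rank, other surfaces with $K<0$ appear. B. Daniel \cite{daniel} proved that the minimal surfaces of constant curvature in $\h^2\times\R$ are the totally geodesic ones and the pieces of the associate surfaces of a limit of catenoids, which has curvature $-1$. He proposed to extend this result to higher dimensional products of space forms. Further examples are the holomorphic isometries of the disc into polydiscs found by N. Mok \cite{mok}. In all these examples, $K$ is the curvature of a totally geodesic surface of the ambient space.

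The aim of this paper is to show that this is a general law. The main result is the following (Theorem \ref{thm:main}): \emph{if a Riemannian symmetric space contains a minimal surface, however small, with constant curvature $K<0$, then it contains a totally geodesic surface with curvature $K$.} Thus $K$ can take only finitely many values, and none in a space of nonnegative curvature. In products of space forms we obtain the exact list of non zero curvatures (Corollary \ref{cor:products}).

We will prove more. A harmonic map with constant energy density from an open set of $\h^2$ to a symmetric space extends to all of $\h^2$, and it is asymptotically totally geodesic in mean (Theorem \ref{thm:harmonic}). The closest earlier results we know concern holomorphic isometries of the disc into bounded symmetric domains. Mok \cite{mok} proved that they extend algebraically, and S. T. Chan and Mok \cite{chanmok} proved by rescaling that they are asymptotically totally geodesic. The maps considered here need not be algebraic, and we have no analytic continuation across the ideal boundary to start from.

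The strategy is to rescale as well, and to study the algebra generated by the derivatives of the map. As in \cite{bryant}, differentiating the energy condition bounds all these derivatives. We show that the bounds hold for formal solutions too, and that the algebra has finite transcendence degree. We then consider a solution that reappears in its own rescalings, and a meromorphic differential $q$ built from its derivatives. By moving among the real points of the algebra, we produce a second solution whose differential is $q$ translated away from the boundary. So $q$ extends across the boundary, and rescaling shows that $q=0$. The separation of holomorphic and antiholomorphic variables in this step is in the spirit of Calabi \cite{calabi53} and S. Webster \cite{webster}. Finally, the family of flat connections of a harmonic map \cite{uhlenbeck} provides enough differentials to force the solution to be totally geodesic.

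The paper is organized as follows. Section \ref{sec:frames} contains the structure equations and the extension result. In Section \ref{sec:algebra} we prove the vanishing of the differentials (Proposition \ref{prop:key}). In Section \ref{sec:recurrent} we deduce that recurrent solutions are totally geodesic. Section \ref{sec:curvature} contains examples, the main theorems and their consequences.

\section{The derivatives of a harmonic map} \label{sec:frames}

\subsection{The structure equations}

Let $N=N_0\times N_1\times\dots\times N_p$ be a simply connected Riemannian symmetric space, where $N_0$ is Euclidean and the other factors are irreducible and not flat. Let $G_0$ be the group of translations of $N_0$ and, for $j\geqslant1$, let $G_j$ be the identity component of the isometry group of $N_j$. We set $G=\prod G_j$ and we fix $o\in N$. Its stabilizer $H=\prod H_j$ is compact and connected. We write $\fg=\fh\oplus\fp$ for the Cartan decomposition. The inner product of $\fp=\mathrm{T}_oN$ is extended bilinearly to $\fp^\C$, and $|a|^2=\langle a,\bar a\rangle$.

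We view $\h^2$ as the half-plane $\{z=x+iy\mid y>0\}$ with the metric $|\rmd z|^2/y^2$. We fix a constant $e>0$. A \emph{solution} is a harmonic map $f$ from a connected open set of $\h^2$ to $N$ such that
\begin{equation} \label{eq:energy}
y^2\langle f_z,f_{\bar z}\rangle=e.
\end{equation}
Solutions are real analytic, and are not assumed to be conformal. A minimal surface with constant curvature $K<0$ is locally the image of a conformal solution with $e=-1/(2K)$.

Let $\cP_f=\{(z,g)\mid g\cdot o=f(z)\}$, a connected principal $H$-bundle over the domain of $f$. On $\cP_f$ we write
$$g^{-1}\rmd g=\omega+\varphi\,\rmd z+\bar\varphi\,\rmd\bar z,$$
where $\omega$ is $\fh$-valued and $\varphi$ is $\fp^\C$-valued. Let $D$ and $\bar D$ be the lifts of $\partial_z$ and $\partial_{\bar z}$ annihilated by $\omega$. For $a\in\fh^\C$, let $Z_a$ be the vertical field with $\omega(Z_a)=a$. These fields span the complexified tangent bundle of $\cP_f$. Harmonicity and the Maurer--Cartan equation give
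\begin{equation} \label{eq:structure}
\bar D\varphi=0,\qquad[D,\bar D]=Z_{[\varphi,\bar\varphi]},\qquad[Z_a,D]=0,\qquad Z_a\varphi=-[a,\varphi].
\end{equation}
We set $\varphi_k=D^k\varphi$. Then $Z_a\varphi_k=-[a,\varphi_k]$ and
$$\bar D\varphi_{k+1}=D\bar D\varphi_k+[[\varphi,\bar\varphi],\varphi_k].$$
So $\bar D\varphi_k$ is a universal polynomial in $\varphi_0,\dots,\varphi_{k-1}$ and $\bar\varphi_0$. In particular, a harmonic map is determined up to $G$ by the values of the $\varphi_k$ at one point.

Let $\cA$ be the polynomial algebra over $\C$ in $y^{\pm1}$ and the coordinates of all $\varphi_k$ and $\bar\varphi_k$, regarded as independent variables. The above formulas and their conjugates define derivations $D$, $\bar D$, $Z_a$ of $\cA$. We grade $\cA$ by
$$\deg\varphi_k=\deg\bar\varphi_k=k+1,\qquad\deg y=-1,$$
so that $D$ and $\bar D$ raise the degree by $1$. For $u\in\cA$, we let $u[f]$ denote the corresponding function on $\cP_f$. For $\xi\in\R$ and $t>0$ we set $f_{\xi,t}(z)=f(\xi+tz)$. If $u$ is homogeneous of degree $d$, then
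\begin{equation} \label{eq:scaling}
u[f_{\xi,t}](z,g)=t^d\,u[f](\xi+tz,g).
\end{equation}
The group of the isometries $z\mapsto\xi+tz$ of $\h^2$ will be denoted by $\Aff$.

\subsection{Formal solutions}

For every solution, the polynomials
$$E_{kl}=D^k\bar D^l\big(\langle\varphi,\bar\varphi\rangle-ey^{-2}\big)$$
vanish. We now prove the converse. No convergence assumption is needed.

\begin{prop} \label{prop:formal}
Let $z_0=x_0+iy_0\in\h^2$ and let $(a_k)$ be a sequence in $\fp^\C$. Assume that all $E_{kl}$ vanish for $y=y_0$, $\varphi_k=a_k$, $\bar\varphi_k=\bar a_k$. Then there exists a solution $f:\h^2\to N$ such that $f(z_0)=o$ and $\varphi_k(z_0,1)=a_k$ for all $k$. Moreover,
\begin{equation} \label{eq:bound}
|a_k|\leqslant C^{k+1}k!\,y_0^{-k-1},
\end{equation}
where $C$ depends only on $N$ and $e$.
\end{prop}

\begin{proof}
We may assume that $z_0=i$. We set $\zeta=z-i$ and we treat $\bar\zeta$ as an independent variable $w$. Let $\eta(\zeta)=\sum a_k\zeta^k/k!$ and $\bar\eta(w)=\sum\bar a_kw^k/k!$; this is the normalized potential of \cite{dpw}. The system
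\begin{equation} \label{eq:goursat}
\partial_wA=[\eta,\Psi],\quad\partial_\zeta\Psi+[A,\Psi]=0,\quad A(\zeta,0)=0,\quad\Psi(0,w)=\bar\eta(w)
\end{equation}
has a unique solution in formal series, with $A$ valued in $\fh^\C$ and $\Psi$ in $\fp^\C$. It expresses that $\alpha=(A+\eta)\rmd\zeta+\Psi\rmd w$ is flat. The operators $\nabla'=\partial_\zeta+\ad A$ and $\nabla''=\partial_w$ satisfy
$$\nabla''\eta=0,\qquad\nabla'\Psi=0,\qquad[\nabla',\nabla'']=-\ad[\eta,\Psi],$$
which are the rules that define $D$ and $\bar D$ on $\cA$. At the origin we have $(\nabla')^k\eta=a_k$ and $(\nabla'')^k\Psi=\bar a_k$. So the hypothesis means that
\begin{equation} \label{eq:formalenergy}
\langle\eta,\Psi\rangle=e\left(1+\frac{\zeta-w}{2i}\right)^{-2}.
\end{equation}

We first prove convergence. We write $\ll$ for the comparison of the norms of the coefficients. Let $c>0$ be such that $|[[u,u'],u'']|\leqslant c^2|u||u'||u''|$ on $\fp^\C$. We set $b_k=|a_k|/k!$, $b(t)=\sum b_kt^k$ and $B(t)=\int_0^tb$. The series
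$$Q=b(w)\left(1-\tfrac12c^2B(\zeta)B(w)\right)^{-2}$$
satisfies $\partial_\zeta Q=c^2b(\zeta)Q\int_0^wQ$ and $Q(0,w)=b(w)$. By \eqref{eq:goursat} and induction on the power of $\zeta$ we get $\Psi-\bar\eta\ll Q-b(w)$, hence
\begin{equation} \label{eq:majorant}
\langle\eta,\Psi\rangle-\langle\eta,\bar\eta\rangle\ll b(\zeta)b(w)\sum_{n\geqslant1}c^{2n}B(\zeta)^nB(w)^n.
\end{equation}
The coefficient of $\zeta^kw^k$ is $b_k^2$ in $\langle\eta,\bar\eta\rangle$. In the right-hand side of \eqref{eq:formalenergy} it is $e(2k+1)\binom{2k}k4^{-k}\leqslant e(k+1)^2$. Comparing these coefficients and taking square roots, we obtain
$$b\ll\frac{\sqrt e}{(1-t)^2}+\frac{c\,bB}{1-cB}.$$
The coefficient of $t^k$ on the right only involves $b_0,\dots,b_{k-1}$. So $B$ is majorized by the solution of
$$\tilde B'=\frac{\sqrt e}{(1-t)^2}\,\frac{1-c\tilde B}{1-2c\tilde B},\qquad\tilde B(0)=0,$$
which is analytic. This proves \eqref{eq:bound}, and $\alpha$ converges on a bidisc whose radius depends only on $N$ and $e$.

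We now apply an $H^\C$-valued gauge transformation, trivial at the origin, so that the $\fh^\C$-part of $\alpha$ vanishes on $\zeta\partial_\zeta+w\partial_w$. In this radial gauge, the Taylor coefficients of the $\fp^\C$-part are the symmetrized covariant derivatives of $\eta$ and of $\Psi$ at the origin. These two families are conjugate to each other. The $\fh^\C$-part is recovered from its curvature by radial integration. So $\alpha$ is $\fg$-valued on $\{w=\bar\zeta\}$. Writing $\alpha=g^{-1}\rmd g$ there, with $g(0)=1$, we get the required solution $g\cdot o$ on a disc of uniform hyperbolic radius.

The same applies at every point of this disc. So the solution can be continued along every path in $\h^2$, and the monodromy theorem concludes the proof.
\end{proof}

In \eqref{eq:goursat}, every term of $\Psi-\bar\eta$ containing $a_l$ is divisible by $\zeta^{l+1}w$, and every term containing $\bar a_l$ is divisible by $\zeta w^{l+1}$. So the coefficient of $\zeta^kw^k$ in \eqref{eq:formalenergy} shows that, for every solution and every $k\geqslant1$,
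\begin{equation} \label{eq:norm}
\langle\varphi_k,\bar\varphi_k\rangle\text{ is a polynomial in }y^{-1},\varphi_0,\bar\varphi_0,\dots,\varphi_{k-1},\bar\varphi_{k-1}.
\end{equation}

\begin{cor} \label{cor:compact}
Every solution extends to $\h^2$. The space $\cX$ of solutions $\h^2\to N$ modulo $G$, with the topology of smooth convergence on compact sets, is compact and metrizable, and $\Aff$ acts continuously on it.
\end{cor}

\begin{proof}
By \eqref{eq:bound}, all covariant derivatives of solutions are uniformly bounded. We normalize $f(i)=o$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

From now on all solutions are defined on $\h^2$, and $[f]$ is the class of $f$ in $\cX$.

\section{Algebraic study of the system} \label{sec:algebra}

Let $f$ be a solution and let $\cA_f=\{u[f]\mid u\in\cA\}$. This is an algebra of analytic functions on a connected manifold, hence a domain. It is stable by conjugation and by $D$, $\bar D$, $Z_a$. Let $\cK$ be its field of fractions.

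\begin{lemma} \label{lem:finite}
There exists a non zero real-valued $s\in\cA_f$ such that $\cA_f[1/s]$ is a finitely generated algebra.
\end{lemma}

\begin{proof}
Let $\cA_k\subset\cA_f$ be generated by $y^{\pm1}$ and the coordinates of $\varphi_l$ and $\bar\varphi_l$ for $l\leqslant k$, and let $\cK_k$ be its field of fractions. We have $D\cA_k\subset\cA_{k+1}$, and $D\bar\varphi_k$ has coordinates in $\cA_{k-1}$.

For $k\geqslant1$, let $V_k$ be the set of pairs $(\delta\varphi_k,\delta\bar\varphi_k)$, where $\delta:\cK_k\to\cK$ is a derivation vanishing on $\cK_{k-1}$. This is a $\cK$-vector space whose dimension is the transcendence degree of $\cK_k$ over $\cK_{k-1}$. It is stable by $(u,u')\mapsto(\bar u',\bar u)$. We set $V'_k=\{u\mid(u,0)\in V_k\}$.

Let $\delta:\cK_{k+1}\to\cK$ be a derivation vanishing on $\cK_k$. Then $\delta\circ D$ is a derivation on $\cK_k$. It vanishes on $\cK_{k-1}$ and on $\bar\varphi_k$, and it maps $\varphi_k$ to $\delta\varphi_{k+1}$. Using also $\delta\circ\bar D$, we get
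$$V_{k+1}\subset V'_k\times\overline{V'_k}.$$
In particular the $V'_k$ decrease, so they equal a fixed space $V'$ for large $k$.

Let $u\in V'$, and let $k$ be so large that $V'_k=V'$ and $u$ has coordinates in $\cK_{k-1}$. Applying to \eqref{eq:norm} the derivation given by $(u,0)$, we get $\langle u,\bar\varphi_k\rangle=0$. Applying to this relation the derivation given by $(0,\bar u)$, we get $|u|^2=0$. So $V'=0$, and $\cK_k$ is algebraic over $\cK_{k-1}$ for some $k$.

Each coordinate $v$ of $\varphi_k$ is then a simple root of a polynomial $\Pi_v$ with coefficients in $\cA_{k-1}$. Differentiating gives $\Pi_v'(v)Dv\in\cA_k$. Let $s=\prod_v|\Pi_v'(v)|^2$. Then $\cA_k[1/s]$ is stable by $D$ and by conjugation, so it equals $\cA_f[1/s]$.
\end{proof}

\begin{defn}
A solution $f$ is \emph{recurrent} if, for almost every $\xi\in\R$, there is a sequence $t_n\to0$ such that $[f_{\xi,t_n}]\to[f_{\xi,1}]$ in $\cX$.
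\end{defn}

\begin{lemma} \label{lem:graded}
Let $f$ be recurrent. Assume that a finite sum $\sum_{n,d}x^nu_{n,d}[f]$ vanishes, where $u_{n,d}\in\cA$ is homogeneous of degree $d$. Then all $u_{n,d}[f]$ vanish.
\end{lemma}

\begin{proof}
Otherwise, we discard the vanishing terms and we let $d_0$ be the largest remaining degree. By \eqref{eq:scaling},
$$\sum_{n,d}t^{d_0-d}(\xi+tx)^nu_{n,d}[f_{\xi,t}]=0.$$
Letting $t$ tend to $0$ along a recurrence sequence, we get $\sum_n\xi^nu_{n,d_0}[f_{\xi,1}]=0$, that is, $\sum_n\xi^nu_{n,d_0}[f]=0$. This holds for infinitely many $\xi$. So all $u_{n,d_0}[f]$ vanish, which is a contradiction.
\end{proof}

Thus, when $f$ is recurrent, $x$ is transcendental over $\cK$ and $\cA_f$ inherits the grading of $\cA$. For $t>0$ we let $\tau_t$ be the automorphism of $\cK$ that multiplies the elements of $\cA_f$ of degree $d$ by $t^d$. It satisfies $\tau_tD\tau_t^{-1}=tD$.

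The next result is the heart of the paper.

\begin{prop} \label{prop:key}
Let $f$ be recurrent and let $d$ be a positive integer. Let $q\in\cK$ satisfy $\bar Dq=0$, $Z_aq=0$ for all $a\in\fh$, and $\tau_tq=t^dq$ for all $t>0$. Then $q=0$.
\end{prop}

\begin{proof}
Since $H$ is connected, $q$ is a function of $z$. It is locally a quotient of two real analytic functions. Complexifying them and fixing a generic value of $\bar z$, we see that $q$ is meromorphic on $\h^2$. Its derivatives $q^{(l)}=D^lq$ belong to $\cK$.

Assume that $q\neq0$. Then $q$ is not constant, since $d>0$. By Lemma \ref{lem:finite} there is a least $n\geqslant1$ such that $q,\dots,q^{(n)}$ are algebraically dependent over $\C$. So $q$ satisfies a polynomial equation
\begin{equation} \label{eq:ode}
R(q,q',\dots,q^{(n)})=0
\end{equation}
such that the partial derivative $R_n$ of $R$ in its last variable does not vanish identically along $q$.

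By Lemma \ref{lem:graded}, $z=x+iy$ is transcendental over $\cK$. So $z,q,\dots,q^{(n-1)}$ are algebraically independent. These functions are meromorphic, so an algebraic relation between them and their conjugates remains true when $z$ and $\bar z$ vary independently. Such a relation is therefore trivial. Consequently the $2n+1$ real functions
\begin{equation} \label{eq:independent}
y,\quad\operatorname{Re}q^{(l)},\quad\operatorname{Im}q^{(l)}\qquad(0\leqslant l<n)
\end{equation}
are algebraically independent.

We replace the element $s$ of Lemma \ref{lem:finite} by a real multiple so that $\cB=\cA_f[1/s]$ contains $q$ and $1/R_n(q,\dots,q^{(n)})$. The real-valued elements of $\cB$ form the coordinate ring of a real affine variety. The real points of this variety are the homomorphisms $\cB\to\C$ that commute with conjugation. The functions \eqref{eq:independent} define a dominant morphism from the variety to the affine space of dimension $2n+1$. By generic smoothness, after replacing $s$ by a multiple again, this morphism is smooth. So it is a submersion on the manifold of real points.

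Evaluation at a point $(z_0,g_0)\in\cP_f$ where $s\neq0$ is a real point $\chi_0$. Hence there is a continuous curve of real points $\chi_\varepsilon$ such that
$$\chi_\varepsilon(y)=y_0+\varepsilon,\qquad\chi_\varepsilon(q^{(l)})=q^{(l)}(z_0)\quad(0\leqslant l<n).$$
For small $\varepsilon$ this also holds for $l=n$, since $q^{(n)}(z_0)$ is a simple root of \eqref{eq:ode}. We fix such an $\varepsilon>0$.

The $E_{kl}$ vanish in $\cA_f$, so they vanish at $\chi_\varepsilon$. By Proposition \ref{prop:formal}, there is a solution $\tilde f$ on the whole of $\h^2$ such that $u[\tilde f](z_0+i\varepsilon,1)=\chi_\varepsilon(u[f])$ for all $u\in\cA$. If $u[f]=0$, then all iterated derivatives of $u[f]$ by $D$, $\bar D$, $Z_a$ vanish. So $u[\tilde f]$ vanishes to infinite order at $(z_0+i\varepsilon,1)$, hence identically. Thus $u[f]\mapsto u[\tilde f]$ is a well defined homomorphism that commutes with the derivations. It extends to $\cB$, since $\chi_\varepsilon(s)\neq0$.

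The image $\tilde q$ of $q$ is, for the same reason as $q$, a meromorphic function on $\h^2$. It satisfies \eqref{eq:ode}, and its derivatives of order at most $n$ at $z_0+i\varepsilon$ are those of $q$ at $z_0$. Since $R_n\neq0$ there, uniqueness for ordinary differential equations gives $q(z)=\tilde q(z+i\varepsilon)$. So $q$ extends meromorphically to $\{y>-\varepsilon\}$.

We now write $qv=u$ with $u,v\in\cA_f$ and $v\neq0$. Applying $\tau_t$ and comparing the powers of $t$, we may assume that $u$ and $v$ come from homogeneous elements of $\cA$, with $\deg u=\deg v+d$. Then by \eqref{eq:scaling}
$$u[f_{\xi,t}]=t^d\,q(\xi+tz)\,v[f_{\xi,t}].$$
We choose a point of recurrence $\xi$ that is not a pole of $q$, and we let $t$ tend to $0$ along a recurrence sequence. We get $u[f_{\xi,1}]=0$. So $q=0$, which is a contradiction.
\end{proof}

\section{Recurrent solutions} \label{sec:recurrent}

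In this section $f=(f_0,\dots,f_p)$ is a recurrent solution with $f(i)=o$. The coordinates of $\partial_zf_0$ satisfy the hypotheses of Proposition \ref{prop:key} with $d=1$. So $f_0$ is constant.

We now fix $j\geqslant1$. We set $\fl=\fg_j^\C$, we let $\psi_k$ be the component of $\varphi_k$ in $\fl$, and we write $\psi=\psi_0$. On $\cK((\lambda))\otimes\fl$ we let $D$, $\bar D$, $Z_a$ and $\tau_t$ act on the coefficients, and we set
$$T=D+\lambda^{-1}\ad\psi,\qquad\bar T=\bar D+\lambda\ad\bar\psi,\qquad U_a=Z_a+\ad a.$$
These are the components of the flat connection $\rmd+\ad\alpha_\lambda$, where $\alpha_\lambda=\omega+\lambda^{-1}\psi\,\rmd z+\lambda\bar\psi\,\rmd\bar z$. By \eqref{eq:structure},
\begin{equation} \label{eq:flat}
[U_a,T]=0,\qquad[T,\bar T]=U_{[\varphi,\bar\varphi]},\qquad\tau_tT\tau_t^{-1}=tT,
\end{equation}
where $U_{[\varphi,\bar\varphi]}$ is a combination of the $U_a$ with coefficients in $\cK$. Let $W=\cK[[\lambda]]\otimes\fl$.

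The next lemma says that the powers of $T$ have poles of bounded order. This is the criterion for finite uniton number of A. Aleman, R. Pacheco and J. Wood \cite{apw}. The proof adapts the cyclic vector argument of N. Katz \cite{katz}, and the endomorphism $\sigma$ that appears in it is analogous to the secondary Higgs field of S. Schulz \cite{schulz}.

\begin{lemma} \label{lem:lattice}
There exist an integer $M\geqslant1$ and a $\cK[[\lambda]]$-module $\Lambda$, with $W\subset\Lambda\subset\lambda^{-M}W$, that is stable by $T$, $\bar T$, $U_a$ and $\tau_t$.
\end{lemma}

\begin{proof}
Let $(v_i)$ be a basis of $\fl$. For each $i$, let
$$T^{n_i}v_i=\sum_{l<n_i}c_{il}T^lv_i,\qquad c_{il}\in\cK((\lambda)),$$
be the first linear relation between the $T^lv_i$. Let $r$ be the maximum of $0$ and of the numbers $-\ord_\lambda(c_{il})/(n_i-l)$. We adjoin a root $\mu$ of $\lambda$ such that $\lambda^r$ is an integer power of $\mu$, taking $\mu=\lambda$ if $r=0$. We set $\cO=\cK[[\mu]]$ and $S=\lambda^rT$.

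By the choice of $r$, the module $\Lambda_i=\bigoplus_{l<n_i}\cO S^lv_i$ is stable by $S$. So $\Lambda=\sum_i\Lambda_i$ is finitely generated, and it is the smallest $\cO$-module that contains $\fl$ and is stable by $S$. By \eqref{eq:flat}, it is stable by $\tau_t$ and by $U_a$. It is then stable by $\bar T$, by induction on the power of $S$. It remains to prove that $r=0$.

Assume that $r>0$. Then $S$ induces a $\cK$-linear endomorphism $\sigma$ of $\Lambda/\mu\Lambda$. By \eqref{eq:flat}, $\sigma$ commutes with the operators induced by $\bar T$ and $U_a$, and $\tau_t\sigma\tau_t^{-1}=t\sigma$. So $\tr\sigma^d$ satisfies the hypotheses of Proposition \ref{prop:key} for every $d\geqslant1$. Hence $\sigma$ is nilpotent, and for every $k$ there is an $l$ such that $S^l\Lambda\subset\mu^k\Lambda$.

We choose an index $i$ for which the maximum defining $r$ is attained. The intersection of $\Lambda$ with the vector space spanned by $\Lambda_i$ is finitely generated, so it lies in $\mu^{-k}\Lambda_i$ for some $k$. Therefore $S^l\Lambda_i\subset\mu\Lambda_i$ for large $l$. But $S$ acts on $\Lambda_i/\mu\Lambda_i$ by the companion matrix of a polynomial that is not a monomial, and such a matrix is not nilpotent. This is a contradiction.
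\end{proof}

\begin{lemma} \label{lem:equivariant}
For every $\gamma\in\Aff$ there exists $g\in G_j$ such that $f_j\circ\gamma=g\circ f_j$.
\end{lemma}

\begin{proof}
For $\lambda\in\C^*$, let $F_\lambda:\cP_f\to\mathrm{GL}(\fl)$ be the solution of $F^{-1}\rmd F=\ad\alpha_\lambda$ with $F(i,1)=\mathrm{Id}$. It is obtained by integrating along a section over $\h^2$ and setting $F(z,gh)=F(z,g)\Ad h$. Multiplication by $F$ transforms $T$, $\bar T$, $U_a$ into $D$, $\bar D$, $Z_a$. So by Lemma \ref{lem:lattice}, all derivatives of $F$ at $(i,1)$ have a pole of order at most $M$ at $\lambda=0$. By analyticity, the Laurent coefficients of $F$ of order less than $-M$ vanish. Since $\overline{F_\lambda}=F_{1/\bar\lambda}$, so do those of order greater than $M$. The same holds for $F^{-1}$, because $F$ preserves the Killing form.

Following \cite{segal}, we consider the spaces
$$\cW(z)=F\cdot\fl[\lambda],\qquad\lambda^M\fl[\lambda]\subset\cW(z)\subset\lambda^{-M}\fl[\lambda].$$
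Since $\det F=1$, they define a map from $\h^2$ to a finite dimensional Grassmannian. This map is holomorphic, because $\bar T$ preserves polynomials in $\lambda$.

We claim that $\cW$ is a rational function of $z$. The operator $T$ acts on the finite dimensional $\cK$-vector space $\Lambda/\lambda^M\Lambda$, and on its exterior powers by the Leibniz rule. Let $v$ generate the top exterior power of the subspace $W/\lambda^M\Lambda$, and let
$$\sum_{l=0}^nc_lT^{n-l}v=0,\qquad c_l\in\cK,\quad c_0=1,$$
be the first linear relation between the $T^lv$. We define the classical invariants $q_l\in\cK$ of this equation by
$$\sum_{l=0}^nc_l\left(D-\frac{c_1}n\right)^{n-l}=D^n+q_2D^{n-2}+\dots+q_n.$$
They do not change when $v$ is multiplied by a function. Since $\tau_tv$ is a multiple of $v$, \eqref{eq:flat} gives $\tau_tq_l=t^lq_l$.

The modules $\Lambda$ and $\lambda^M\Lambda$ are determined by subspaces of the finite dimensional space $\lambda^{-M}W/\lambda^MW$. So we can evaluate them on a small open set of $\cP_f$ where finitely many denominators do not vanish. They are stable by the flat connection, so their images by $F$ are constant there. Thus $F$ transforms $v$ into a multiple of a holomorphic Pl\"ucker vector $v_0(z)$ of $\cW(z)$, and the $q_l$ are the invariants of $v_0$. Hence $\bar Dq_l=Z_aq_l=0$, and Proposition \ref{prop:key} gives $q_l=0$. So a holomorphic multiple of $v_0$ has vanishing $n$-th derivative, and is a polynomial. This proves the claim.

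By conjugation, $F\cdot\fl[\lambda^{-1}]$ is a rational function of $\bar z$. So its intersection with $\cW$, which is $F\cdot\fl$, is a rational function of $(x,y)$. Evaluating its elements at $\lambda=\pm1$, we find that $F_1F_{-1}^{-1}$ is a rational function of $(x,y)$.

Let $\theta$ be the Cartan involution of $\fg_j$. Then $F_1=\Ad g$ and $F_{-1}=\theta F_1\theta$. Near $z=i$, we choose the frame $g(z)$ in $\exp\fp$ and close to the identity. Then $F_1F_{-1}^{-1}=(\Ad g)^2$ on $\fl$. So $\Ad g|_\fl$ is an algebraic function of $(x,y)$, and so are all the $\psi_k$ in this frame.

Let $u$ be an $H_j$-invariant polynomial in the $\psi_k$ and $\bar\psi_k$, homogeneous of degree $d$ for our grading. Then $y^du$ is an element of $\cA_f$ of degree $0$ that is algebraic over $\C(x,y)$. By Lemma \ref{lem:graded} it is algebraic over $\C$, hence constant. Invariant polynomials separate the orbits of the compact group $H_j$. So, for every $l$, the $H_j$-orbit of $(y^{k+1}\psi_k)_{k\leqslant l}$ does not depend on the point. By compactness of $H_j$, the same holds for the whole sequence. By \eqref{eq:scaling}, this means that $f_j\circ\gamma$ and $f_j$ have the same derivatives at $i$ in suitable frames. So they differ by an element of $G_j$.
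\end{proof}

\begin{thm} \label{thm:recurrent}
Every recurrent solution is totally geodesic.
\end{thm}

\begin{proof}
It suffices to treat each $f_j$ with $j\geqslant1$. The pairs $(\gamma,g)$ such that $f_j\circ\gamma=g\circ f_j$ form a closed subgroup of $\Aff\times G_j$. By Lemma \ref{lem:equivariant} it projects onto $\Aff$, and the kernel is compact. The Lie algebra $\mathfrak{c}$ of the kernel is an ideal. A complement of $\mathfrak{c}$ that is invariant by the kernel therefore commutes with $\mathfrak{c}$. We lift the generators of translations and dilations to elements $X'$ and $Y$ of this complement. Then $X=[Y,X']$ belongs to $X'+\mathfrak{c}$, and $[Y,X]=X$.

We keep the names $X$ and $Y$ for the components in $\fg_j$. Then $f_j=g\cdot o$ with
$$g=\exp(xX)\exp((\log y)Y),\qquad g^{-1}\rmd g=\frac{X\rmd x+Y\rmd y}y.$$
The harmonicity of $f_j$ reads
\begin{equation} \label{eq:XY}
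[X_\fh,X_\fp]+[Y_\fh,Y_\fp]=Y_\fp.
\end{equation}

If $N_j$ is compact, then $\ad Y$ is skew-symmetric, so $X=0$. The inner product of \eqref{eq:XY} with $Y_\fp$ gives $Y_\fp=0$. So $f_j$ is constant.

If $N_j$ is not compact, we set $X^*=-\theta X$, and we use the standard inner product on $\fg_j$, for which $\ad X^*$ is the adjoint of $\ad X$. Then \eqref{eq:XY} becomes
$$[X,X^*]+[Y,Y^*]=2Y_\fp.$$
We take the inner product with $[Y,Y^*]=2[Y_\fh,Y_\fp]$, which is orthogonal to $Y_\fp$. By the Jacobi identity, and since $\langle[Y^*,X],X\rangle=|X|^2$,
$$\langle[X,X^*],[Y,Y^*]\rangle=|[Y^*,X]|^2-|[Y,X]|^2=|[Y^*,X]-X|^2.$$
So we obtain
$$|[Y^*,X]-X|^2+|[Y,Y^*]|^2=0.$$
Hence $Y_\fh$ commutes with $Y_\fp$ and with $X_\fp$, and
$$[X_\fh,X_\fp]=Y_\fp,\qquad[X_\fh,Y_\fp]=-X_\fp.$$
The frame $(e_1,e_2)=(y\partial_x,y\partial_y)$ of $\h^2$ satisfies $\nabla_{e_1}e_1=e_2$, $\nabla_{e_1}e_2=-e_1$ and $\nabla_{e_2}e_1=\nabla_{e_2}e_2=0$. Its image by $\rmd f_j$ is $(X_\fp,Y_\fp)$. So the above relations say that $\nabla\rmd f_j=0$.
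\end{proof}

\section{Minimal surfaces with constant negative curvature} \label{sec:curvature}

We begin with examples, which show that recurrence cannot be removed from Theorem \ref{thm:recurrent}.

\begin{ex} \label{ex:helicoids}
Let $a^2+b^2=1$. Using the hyperboloid model of $\h^3$, we consider the immersion into $\h^3\times\R$ given by
$$(\rho,t)\mapsto(\cosh\rho\cosh at,\ \cosh\rho\sinh at,\ \sinh\rho\cos bt,\ \sinh\rho\sin bt;\ bt).$$
The induced metric is $\rmd\rho^2+\cosh^2\rho\,\rmd t^2$, so $K=-1$. The $\rho$-curves are geodesics and the acceleration of the $t$-curves is parallel to $\partial_\rho$, so the surface is minimal. By the Gauss equation, the squared norm of its second fundamental form is $2b^2/\cosh^2\rho$. For $b=0$ it is a totally geodesic plane. For $a=0$ it is the helicoid of $\h^2\times\R$ that appears in the classification of \cite{daniel}.

Another example is Mok's square root map $z\mapsto(\sqrt z,i\sqrt z)$ from $\h^2$ to $\h^2\times\h^2$, which is holomorphic and isometric \cite{mok}.
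\end{ex}

\begin{thm} \label{thm:harmonic}
Let $N$ be a simply connected Riemannian symmetric space, and let $f$ be a harmonic map with constant energy density from a connected open set of $\h^2$ to $N$. Then
\begin{itemize}
\item $f$ extends to $\h^2$, and all covariant derivatives of $\rmd f$ are bounded,
\item for every bounded interval $I\subset\R$,
\begin{equation} \label{eq:mean}
\lim_{L\to+\infty}\frac1L\int_0^L\!\!\int_I|\nabla\rmd f|^2\big(\xi+i\exp(-s)\big)\,\rmd\xi\,\rmd s=0,
\end{equation}
\item there exist isometries $\gamma_n$ of $\h^2$ and $g_n$ of $N$ such that $g_n\circ f\circ\gamma_n$ converges smoothly on compact sets to a totally geodesic map with the same energy density.
\end{itemize}
\end{thm}

\begin{proof}
We may assume that $f$ is not constant, so that it is a solution for some $e>0$. The first assertion follows from Corollary \ref{cor:compact}.

Let $m$ be an $\Aff$-invariant probability measure on $\cX$. By the Poincar\'e recurrence theorem, for $m$-almost every class $[h]$ there is a sequence $t_n\to0$ such that $[h_{0,t_n}]\to[h]$. By translation invariance and Fubini's theorem, $m$-almost every solution is recurrent. So by Theorem \ref{thm:recurrent}, the support of $m$ consists of totally geodesic maps.

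Let $m_L$ be the image of the normalized Lebesgue measure of $I\times[0,L]$ by the map $(\xi,s)\mapsto[f_{\xi,\exp(-s)}]$. A fixed dilation acts on the parameters by a fixed shift of $s$. The translation by $b$ acts by the shift $\xi\mapsto\xi+b\exp(-s)$. So every weak limit $m$ of $m_L$ as $L\to+\infty$ is $\Aff$-invariant, and such limits exist since $\cX$ is compact. The continuous function $[h]\mapsto|\nabla\rmd h|^2(i)$ vanishes on the support of $m$, which proves \eqref{eq:mean}. This support is not empty and lies in the closure of the orbit of $[f]$, which proves the last assertion.
\end{proof}

\begin{thm} \label{thm:main}
Let $N$ be a Riemannian symmetric space and let $K<0$. Then $N$ contains an immersed minimal surface with constant curvature $K$ if and only if it contains an immersed totally geodesic surface with constant curvature $K$.
\end{thm}

\begin{proof}
We may assume that $N$ is simply connected. A small piece of the minimal surface is a solution with $e=-1/(2K)$. By Theorem \ref{thm:harmonic} there is a totally geodesic solution with the same $e$. Its induced metric is parallel on $\h^2$, so it is a multiple of the hyperbolic metric. By \eqref{eq:energy} the factor is $2e$, so its curvature is $K$. The converse is obvious.
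\end{proof}

\begin{rem}
Totally geodesic maps $\h^2\to N$ come from homomorphisms $\varrho$ from $\mathfrak{sl}_2(\R)$ to the sum of the noncompact $\fg_j$ that commute with the Cartan involutions. The curvature is given by $-1/K=|\varrho(\mathrm{diag}(\frac12,-\frac12))|^2$. These homomorphisms form finitely many classes after complexification \cite{kostant}, so $K$ takes finitely many values. For instance, in $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$ with the metric $\tr(XY)$ on $\fp$, the negative constant curvatures of minimal surfaces are exactly the numbers
$$K=-\frac{12}{\sum_l(n_l^3-n_l)},$$
where $n=\sum_ln_l$ is a partition with some $n_l\geqslant2$. If $N$ has no factor of noncompact type, for instance if $N=\C\mathbb{P}^n$, then there is no minimal surface with constant negative curvature. For spheres this is Bryant's theorem \cite{bryant}.
\end{rem}

\begin{cor}
A complete minimal surface with finite area and constant negative curvature in a locally symmetric space is totally geodesic.
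\end{cor}

\begin{proof}
The universal cover of the surface gives a solution $f:\h^2\to N$ such that $|\nabla\rmd f|^2$ is invariant by a lattice. This function is bounded and uniformly continuous. By the ergodicity of the geodesic flow, its averages along almost every geodesic tend to its mean value on the surface. Since geodesics with the same endpoint are asymptotic, the same holds along the vertical ray ending at $\xi$, for almost every $\xi$. By \eqref{eq:mean} the mean value is $0$.
\end{proof}

We now turn to the products considered in \cite{daniel}. We let $\mathbb{M}^n(c)$ denote the simply connected space form of dimension $n$ and curvature $c$.

\begin{cor} \label{cor:products}
Let $N=\R^{n_0}\times\prod_{j=1}^p\mathbb{M}^{n_j}(c_j)$, where $n_j\geqslant2$ and $c_j\neq0$ for $j\geqslant1$. A number $K\neq0$ is the curvature of a minimal surface of constant curvature in $N$ if and only if
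\begin{itemize}
\item either $1/K=\sum_{j\in J}1/c_j$ for some non empty set $J\subset\{j\mid c_j<0\}$,
\item or $1/K=\sum_{c_j>0}k_j(k_j+1)/(2c_j)$ for some integers $k_j$, not all zero, with $0\leqslant2k_j\leqslant n_j$.
\end{itemize}
\end{cor}

\begin{proof}
Each component of a totally geodesic map $\h^2\to N$ is constant or is a homothety onto a totally geodesic plane of a hyperbolic factor. So the case $K<0$ follows from Theorem \ref{thm:main}.

For $K>0$ we use the following results of Calabi \cite{calabi67}. A non constant harmonic map $\s^2\to\mathbb{M}^n(c)$, with $c>0$, is full in a great sphere of even dimension $2k$, and it lifts to a horizontal holomorphic curve in $\mathrm{SO}(2k+1)/\mathrm{U}(k)$. If it is a homothety, then its induced curvature is $2c/(k(k+1))$, and all these values occur. Products of such homotheties realize the curvatures in the statement.

Conversely, let $K>0$ be the curvature of a minimal surface in $N$. The proof of Proposition \ref{prop:formal} applies with $e(1+\zeta w)^{-2}$ in the right-hand side of \eqref{eq:formalenergy}, since the coefficient of $\zeta^kw^k$ still has modulus at most $e(k+1)^2$. So a piece of the surface extends to a harmonic map $f:\s^2\to N$. Its Euclidean and hyperbolic components are constant, by the maximum principle.

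For each non constant component $f_j$, the horizontal lift gives
$$\langle\partial_zf_j,\partial_{\bar z}f_j\rangle=\beta_j\,\partial_z\partial_{\bar z}\log P_j(z,\bar z),$$
where $\beta_j>0$ and $P_j$ is the squared norm of a nowhere vanishing vector of polynomials in $z$. Hence
$$\sum_j\beta_j\,\partial_z\partial_w\log P_j(z,w)=e(1+zw)^{-2}.$$
Every irreducible factor of $P_j$ depends on both variables, so it produces a double pole in the left-hand side. These poles cannot cancel, since the $\beta_j$ are positive. So $P_j$ is a multiple of a power of $1+zw$. Thus $f_j$ is a homothety, which concludes the proof.
\end{proof}

\begin{rem}
Our results determine the curvature of the surfaces and their behaviour at infinity, but not the surfaces themselves. Example \ref{ex:helicoids} shows that a list would be longer than in $\h^2\times\R$, already in $\h^3\times\R$. We do not know whether $|\nabla\rmd f|$ tends to $0$ pointwise at almost every point of the ideal boundary, as it does in the holomorphic case \cite{chanmok}.
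\end{rem}

\begin{rem}
Section \ref{sec:recurrent} relies on the spectral parameter $\lambda$, which is specific to surfaces. We do not know whether Theorem \ref{thm:main} extends to minimal isometric immersions of open sets of $\h^n$ for $n\geqslant3$, even when $N$ is a sphere.
\end{rem}

\end{document}
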